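# Randomized Agreement Against an Oblivious Scheduler Takes $\log^* n$ Steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randomization lets concurrent processes agree in spite of a nondeterministic scheduler. The most favorable case is an *oblivious* scheduler, which fixes the interleaving before any coin is flipped. It has been open whether a constant number of steps per process then suffices. We prove that it does not. In every binary consensus protocol for $n$ processes, some fixed schedule leaves a process undecided after $\log^* n-O(1)$ of its own steps with probability $0.99$. This holds even with unit-cost snapshots, swap and fetch-and-add, and in that model it is tight up to an additive constant. We obtain equally tight bounds for common coins and for $k$-set agreement. All the lower bounds follow from one theorem: there is a random schedule, independent of the program, under which every average over the local states of certain processes is almost deterministic.

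## 1 Introduction

A concurrent randomized program has two sources of uncertainty: its own coins and the order in which its threads run. Zilberstein, Kozen, Silva and Tassarotti [1] developed Demonic Outcome Logic for reasoning about randomization together with adversarial choice. They use it to prove that a coin stays fair whatever the adversary does, and that a loop makes progress with probability bounded away from zero. Their stated target is shared-memory protocols, and later logics treat concurrency [2] and adversaries that cannot see the coins [3].

Such logics establish a specification once a protocol is given. We ask which specifications a fast protocol can satisfy at all. The basic tasks are to flip one coin that every process sees and, more generally, to reach consensus.

Against a scheduler that sees the coins, the answer is known: consensus from registers costs $\Theta(n^2)$ steps in total [4]. Against an oblivious scheduler, the expected cost per process has fallen from $O(\log n)$ [5] to $O(\log\log n)$, and to $O(\log^* n)$ with unit-cost snapshots [6]. To our knowledge, no lower bound growing with $n$ was known for binary consensus against this scheduler, even for plain registers. We make four contributions.

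1. ***A Concentration Theorem.*** We construct one distribution on oblivious schedules that defeats all short protocols at once. It singles out $d$ processes. The fraction of them satisfying any given local property has variance $O(1/d)$, as it would if they had never communicated.

2. ***A Tight Bound for Consensus.*** Consensus needs $\log^* n-O(1)$ steps per process, even to succeed with small constant probability. The bound applies to plain registers. It also proves that the snapshot algorithm of Aspnes [6] is asymptotically optimal.

3. ***A Tight Bound for Set Agreement.*** If $k$ different decisions are allowed, the threshold in our model is $\log^* n-\log^* k\pm O(1)$, for every $k$.

4. ***Limits on Outcome Specifications.*** We determine how long the threads of a program must be for the outcome triple of a common coin to be valid.

Section 2 explains the ideas, and Section 3 defines the model and states the main theorem. Section 4 constructs the schedule, and Section 5 applies it. Sections 6 and 7 discuss related work and remaining questions. The longer proofs are in the appendices.

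## 2 An Overview of the Lower Bound

### 2.1 Adversaries That Move First

The opening example of [1] compares an adversary that guesses a coin after the flip with one that guesses before it. The first can always be right, and the second is right half of the time.

An oblivious scheduler is of the second kind. Write $C_\sigma$ for the sequential program obtained from the threads by an interleaving $\sigma$, and $\mathbin{\&}$ for demonic choice. An oblivious scheduler runs the program
$$C_{\sigma_1}\mathbin{\&}C_{\sigma_2}\mathbin{\&}\cdots,$$
in which all nondeterminism is resolved at the start. It cannot wait for an unlucky coin and then exploit it. Our scheduler instead prevents the processes from acquiring any common randomness.

### 2.2 Why the Iterated Logarithm Appears

Consider one round of Aspnes's protocol. Each process publishes a candidate with a random priority, reads the memory, and adopts the best candidate it sees. Only candidates that were the best so far can survive. So $m$ candidates shrink to about $\ln m$, and $\log^* n$ rounds leave a constant number.

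A scheduler can make this analysis tight. It releases the processes in batches, each much larger than the last. Every batch probably contains a new best candidate, so processes that read after different batches adopt nearly independent candidates. Keeping $d$ independent processes for one more round costs a population exponential in $d$.

### 2.3 From One Protocol to All Protocols

An arbitrary protocol has three further resources, and the schedule must answer each of them.

- *It can reread old rounds.* Once a round has ended, its contents are a common random value. We therefore hold back processes at every stage of the protocol and release growing batches of each kind until the end.
- *It can amplify rare observations.* One process that learns something global can announce it. We therefore let very few processes take another step: fewer than the square root of the number available.
- *It can learn about order from overwriting.* Batches are thus not interchangeable. We show that a large batch nevertheless masks a smaller one that preceded it.

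We then write the variance of an outcome as a sum over the successive random choices, and bound each term.

## 3 Semantics of Protocols

### 3.1 States, Steps, and Schedules

There are $n$ processes and countably many shared registers of unrestricted size. A *memory* $m$ assigns a value to each register, and the initial memory is fixed. A *write* $w$ consists of a register and a value. We denote by $m\triangleleft w$ the result of applying $w$ to $m$, and extend this notation to lists of writes.

**Definition 3.1 (Protocol).** The initial local state of a process consists of its identity, its input and a private random tape. The tapes are independent of each other and of the inputs. A *protocol* is a pair of total measurable maps $\mathsf{wr}$ and $\mathsf{next}$. A *step* by a process in local state $s$ is the atomic transition
$$(s,m)\longmapsto\big(\mathsf{next}(s,m),\ m\triangleleft\mathsf{wr}(s)\big).$$
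A *schedule* is a sequence of process identities, chosen independently of the tapes.

A step thus reads the entire memory and performs one write. The only restriction is that the write is chosen before the read. A halted process writes to a dummy register and keeps its state, and such idle steps are not counted in upper bounds.

Each operation on the following objects is exactly one step.

- Reads and snapshots use a dummy write.
- Writes, swap and test-and-set are immediate.
- Objects whose updates commute, such as fetch-and-add counters and max registers, use one register per process. Each process records its own updates there, and these records determine the value of the object.

Our lower bounds therefore hold for any collection of these objects.

### 3.2 Agreement

**Definition 3.2 (Set Agreement).** In *$k$-set agreement*, inputs lie in $\{0,\dots,k\}$, and a process may record an irrevocable decision in its local state. For all inputs and schedules, two conditions must hold almost surely:

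- every decision is the input of some process (*validity*);
- at most $k$ distinct values are decided.

*Binary consensus* is the case $k=1$.

Logarithms are in base two, and $\log^* x$ is the number of logarithms needed to bring $x$ to at most $1$.

**Theorem 3.3 (Main Theorem).** *Let $1\le k<n$ and $0<\varepsilon<1$.*

1. *Suppose that $1\le t\le \log^* n-\log^*(k/\varepsilon)-5$. For every $k$-set agreement protocol there are fixed inputs, a fixed schedule, and a process scheduled $t$ times, such that this process decides within those $t$ steps with probability at most $\varepsilon$.*

2. *There is a $k$-set agreement protocol such that, for all inputs and schedules, with probability at least $1-\varepsilon$ no process needs more than*
$$T=\log^* n-\log^* k+\lceil\log(1/\varepsilon)\rceil+8$$
*steps to decide. The expected maximum number of steps is at most $T/(1-\varepsilon)$.*

Part (1) is the new result. Part (2) is Aspnes's algorithm [6], combined with a standard commit test [7] and counted in our model. We prove it in Appendix D to make the comparison exact.

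## 4 The Demonic Schedule

### 4.1 Masking Earlier Writes

Fix writes $w_1,\dots,w_\ell$ and probabilities $q_1,\dots,q_\ell\in[0,1)$. A *batch* $B$ is the random sublist that keeps each $w_a$ independently with probability $q_a$. For a measurable function $F$ from memories to $[0,1]$, put
$$G(m)=\mathbb E\,F(m\triangleleft B).$$
Thus $G$ describes what a test made after the batch can tell about the memory before it. One extra write has little effect on $G$, on average over the choice of that write.

**Lemma 4.1 (Masking a Write).** *For every memory $m$,*
$$\sum_{a=1}^{\ell} q_a\big(G(m\triangleleft w_a)-G(m)\big)^2\le\frac14.$$

The same is then true of a whole smaller batch.

**Lemma 4.2 (Masking a Batch).** *Let $M\ge1$. Let $B'$ be a batch with probabilities $q'_a\le q_a/M$, and let $O$ be an independent random index with $\Pr[O=a]\le q_a/M$ for all $a$. For every memory $m$,*
$$\operatorname{Var}\,G(m\triangleleft B'\triangleleft w_O)\le\frac1{2M}.$$

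Both lemmas are proved in Appendix A. Their bounds do not depend on the registers or values written, which is why one schedule works for all protocols.

### 4.2 Tickets and Slots

Fix integers $t\ge1$ and $d\ge16$. Set $N_t=d$ and, for $j=t-1,\dots,0$,
$$M_{j+1}=N_{j+1}^2,\qquad K_j=M_{j+1}^{\,2N_{j+1}},\qquad N_j=K_j^3 .$$

We first describe an idealized experiment. It maintains a memory and a collection of *tickets*. Ticket $(j,b)$, for $0\le j\le t$ and $1\le b\le N_j$, belongs to *generation* $j$. It stores the local state of a process that has taken $j$ steps. Ticket $(0,b)$ stores the initial state of process $b$.

To *call* a ticket storing $s$ is to apply $\mathsf{wr}(s)$ to the memory. The ticket itself does not change, so the experiment may call it again.

The tickets of positive generation are created in lexicographic order, each in its own *slot*. Slot $(i,a)$ has two parts.

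1. **Batch.** Go through the tickets of generations $j<i$ in lexicographic order and call each one independently. For a ticket of generation $j$, the probability is
$$M_{j+1}^{\,u-1}/N_j,$$
where the current slot is the $u$-th among the slots $(i',a')$ with $i'>j$.

2. **Promotion.** Pick a ticket of generation $i-1$ uniformly at random, and let $s$ be its state. Store $\mathsf{next}(s,m)$ in ticket $(i,a)$, where $m$ is the current memory. Then call the picked ticket.

All these choices are independent. Since $u\le N_{j+1}+\dots+N_t\le2N_{j+1}$, each batch probability is less than $K_j/N_j<1$.

Call a run *clean* if no ticket is called twice. A clean run is a real execution, as follows. Let process $b$ own ticket $(0,b)$, and let each new ticket inherit the owner of the ticket promoted in its slot. List the owners of the called tickets in the order of the calls. By induction on the calls, every process owns at most one uncalled ticket. That ticket stores its current state, and its generation counts the steps the process has taken. So the experiment is the execution of the listed schedule.

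In a clean run, the $d$ tickets of generation $t$ have distinct owners, whom we call the *witnesses*. Cleanness, the schedule and the witnesses depend only on the choices made in the slots. They do not depend on the protocol, the inputs or the tapes.

### 4.3 Concentration of Outcomes

Let $\mathcal S_{t,d}$ be the distribution of the schedule and its witnesses, conditioned on a clean run. Each process is scheduled at most $t$ times, and each witness exactly $t$ times. Put $\mathrm{tow}_0(x)=x$ and $\mathrm{tow}_{j+1}(x)=2^{\mathrm{tow}_j(x)}$.

**Theorem 4.3 (Concentration).** *Let $t\ge1$, $d\ge16$ and $n\ge\mathrm{tow}_t(d^3)$. Run any protocol on mutually independent inputs, under a schedule drawn independently from $\mathcal S_{t,d}$. Let $\varphi$ be a measurable map from local states to $[0,1]$, and let $A$ be its average over the final states of the witnesses. Then*
$$\operatorname{Var}A\le\frac4d,$$
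*where the variance is over the schedule, the inputs and the tapes.*

The proof is in Appendix B. The randomness of a slot can affect $A$ through the ticket it creates or through the memory it leaves behind. The ticket is almost never used, and the memory is masked by the next batch.

The following estimate, proved in Appendix C, translates the size condition.

**Lemma 4.4.** *If $x>1$, $d\le33x^3$ and $t\le\log^* n-\log^* x-5$, then $n\ge\mathrm{tow}_t(d^3)$.*

## 5 Case Studies

### 5.1 Consensus and Set Agreement

We tune the inputs so that all decisions are equally likely. If that likelihood were substantial, concentration would make all the decisions appear in one execution.

The tuning uses the Knaster–Kuratowski–Mazurkiewicz lemma [8]. Let $C_0,\dots,C_k$ be closed subsets of the simplex of distributions on $\{0,\dots,k\}$. If every $\alpha$ lies in some $C_v$ with $\alpha_v>0$, then the sets have a common point.

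*Proof of Theorem 3.3(1).* Let $d=\lceil4(k+1)^3/\varepsilon^2\rceil$. Then $16\le d\le33(k/\varepsilon)^3$, so Theorem 4.3 applies by Lemma 4.4.

Draw the inputs independently from a distribution $\alpha$, and draw the schedule from $\mathcal S_{t,d}$. Let $A_v$ be the fraction of witnesses that have decided $v$, and put $a_v(\alpha)=\mathbb E A_v$. Each $a_v$ is a polynomial in $\alpha$. By validity, it vanishes when $\alpha_v=0$.

The closed sets
$$C_v=\{\alpha : a_v(\alpha)=\max\nolimits_u a_u(\alpha)\}$$
satisfy the hypothesis of the lemma. A positive maximum is attained in the support of $\alpha$, and a zero maximum is attained at every $v$. Hence for some $\alpha$ all the $a_v(\alpha)$ have one value $a$.

At most $k$ values are decided, so almost surely some $A_v$ is zero. If $a>0$, Chebyshev's inequality gives
$$1\le\sum_{v=0}^k\Pr[A_v=0]\le\frac{4(k+1)}{d\,a^2}.$$
Whether or not $a>0$, the expected fraction of witnesses that have decided is therefore
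$$(k+1)\,a\le\frac{2(k+1)^{3/2}}{\sqrt d}\le\varepsilon .$$

This quantity averages the probability of deciding over the inputs, the schedule and the choice of a witness. All three are independent of the tapes, so some fixed choice of them has probability at most $\varepsilon$. ∎

The schedule is finite and can be continued fairly, so no process has to crash.

**Corollary 5.1.** *In the model of Definition 3.1, the optimal worst-case expected number of steps per process for binary consensus is $(1+o(1))\log^* n$. The lower bound also holds for read/write registers. With unit-cost snapshots and separate writes, the optimum is $\Theta(\log^* n)$.*

*Proof.* Take $k=1$ and $\varepsilon=1/\log^* n$ in both parts of Theorem 3.3. The lower bound transfers by Section 3.1, and the upper bound for separate snapshots and writes is due to Aspnes [6]. ∎

Theorem 3.3 also limits termination arguments. The bounded variant rule of [1] turns a rank bound $N$ and a progress probability $p$ into a probability $p^N$ of stopping within $N$ iterations. Suppose an argument of this shape guarantees each process a decision within $t\ge1$ of its own steps, with probability above $\varepsilon$. Then $t+\log^*(1/\varepsilon)>\log^* n-5$, so $t$ and $\varepsilon$ cannot both be independent of $n$.

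### 5.2 The Common Coin as an Outcome Triple

In the notation of [1], the assertion $\lceil P\rceil\oplus_p\top$ says that $P$ holds with probability at least $p$.

Consider $n$ threads without inputs, started in a fixed state $\mathsf{init}$. Thread $i$ takes $t\ge1$ steps and leaves a bit in its local variable $x_i$. Let $C$ be the demonic choice among all the interleavings $C_\sigma$, as in Section 2.1. The threads form a *common coin with parameter $p$* if the following triple is valid:
$$\big\langle\lceil\mathsf{init}\rceil\big\rangle\ \ C\ \ \Big\langle\big(\lceil\textstyle\bigwedge_i x_i=0\rceil\oplus_p\top\big)\wedge\big(\lceil\bigwedge_i x_i=1\rceil\oplus_p\top\big)\Big\rangle .$$
Equivalently, under every interleaving, each unanimous outcome has probability at least $p$.

**Theorem 5.2.** *Let $0<p<1/2$. Every common coin with parameter $p$ has*
$$t>\log^* n-\log^*(1/p)-5 .$$
*Conversely, there is one with $t=\log^* n+O_p(1)$.*

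*Proof.* Suppose that the inequality fails, and put $d=\lfloor8/p\rfloor+1$. Then $16\le d\le33/p^3$, so Theorem 4.3 applies.

Draw a schedule from $\mathcal S_{t,d}$ and extend it to a full interleaving. The witnesses have already finished, so the extension does not change their bits. The average $A$ of those bits equals $0$ with probability at least $p$, and equals $1$ with probability at least $p$. With $\mu=\mathbb EA$,
$$\operatorname{Var}A\ge p\mu^2+p(1-\mu)^2\ge p/2>4/d,$$
a contradiction. The converse is proved in Appendix D. ∎

### 5.3 Implementing Compare-and-Swap

One compare-and-swap operation per process solves consensus [9]. Each process tries to replace an initial blank by its input. It decides the old value if that was not blank, and its own input otherwise.

By Corollary 5.1, every linearizable randomized implementation of compare-and-swap from the objects of Section 3.1 needs $(1-o(1))\log^* n$ expected steps per operation against an oblivious scheduler.

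## 6 Related Work

***Program Logics.*** The assertion language and the demonic reading of Section 5.2 come from [1]. Its successors treat concurrency [2] and oblivious adversaries [3]. Our theorems concern the validity of specifications, so they constrain every sound logic for these models.

***Algorithms for Oblivious Schedulers.*** The closest work is that of Aspnes [6], whose priority protocol suggested the geometric batches. The commit test of Appendix D follows Yang, Neiger and Gafni [7]. Giakkoupis and Woelfel [10] implement test-and-set from registers in $O(\log^* n)$ expected steps. Our theorem gives no lower bound for that problem, since test-and-set is a single step in our model.

***Earlier Lower Bounds.*** Attiya and Censor-Hillel [11] show that the probability of not having reached consensus decreases at most exponentially with time, even under a weak scheduler. That bound is compatible with constant expected time. Aspnes and Ellen [12] prove a bound for anonymous processes that grows with the number of input values, and is constant for binary inputs. The bound of Attiya and Censor [4] needs a scheduler that sees the coins.

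***Proof Techniques.*** Holding processes back so that their writes later hide other activity is the covering method of Burns and Lynch [13]. Randomized layered schedules were used for a renaming lower bound by Alistarh, Aspnes, Giakkoupis and Woelfel [14]. Lemma 4.2 is an analogue, for overwriting, of the fact that a sum of i.i.d. variables has small maximal correlation with a short partial sum [15]. Paying one exponential per round recalls Linial's coloring bound [16]. Sperner-type arguments are the standard route to the deterministic impossibility of set agreement [17, 18].

## 7 Conclusion

A scheduler that sees no coins can still deny $n$ processes common randomness for $\log^* n-O(1)$ steps. This rules out constant-time consensus and common coins from registers, snapshots, swap and fetch-and-add. When a step may read the whole memory, it fixes the time needed for any constant success probability up to an additive constant.

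We leave two questions open. For plain read/write registers, the cost of binary consensus now lies between $\Omega(\log^* n)$ and $O(\log\log n)$. A better lower bound would have to use the fact that a step reads only one register. We also do not know whether test-and-set from registers requires $\Omega(\log^* n)$ steps.

# Appendix

## A The Masking Lemmas

*Proof of Lemma 4.1.* Let $\xi_a$ indicate whether $B$ keeps $w_a$, and put $g=F(m\triangleleft B)$. For a register $r$, let $\xi^r$ be the vector of those $\xi_a$ for which $w_a$ writes to $r$, and put $h_r(\xi^r)=\mathbb E[g\mid\xi^r]$.

The vectors $\xi^r$ are independent. So the variables $h_r-\mathbb Eg$ are projections of $g-\mathbb Eg$ onto mutually orthogonal subspaces, and Bessel's inequality gives
$$\sum_r\operatorname{Var}h_r\le\operatorname{Var}g\le\tfrac14 .\tag{1}$$

Fix $r$ and let $z=\Pr[\xi^r=0]$. Suppose that $w_a$ writes to $r$, and let $e_a$ be the value of $\xi^r$ that keeps only $w_a$. Compare $m\triangleleft w_a\triangleleft B$ with $m\triangleleft B$.

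- If $\xi^r\ne0$, the batch overwrites $r$ and the two memories are equal.
- If $\xi^r=0$, the first is the memory that $m\triangleleft B$ would be if $\xi^r$ were replaced by $e_a$.

Therefore
$$G(m\triangleleft w_a)-G(m)=z\,\big(h_r(e_a)-h_r(0)\big).$$

The variance of $h_r$ is the sum, over unordered pairs $\{x,y\}$, of $\Pr[\xi^r=x]\Pr[\xi^r=y]\,(h_r(x)-h_r(y))^2$. Keep only the pairs $\{0,e_a\}$, and note that $\Pr[\xi^r=e_a]=zq_a/(1-q_a)\ge zq_a$. This gives
$$\operatorname{Var}h_r\ \ge\sum_{a:\ w_a\text{ writes to }r}q_a\big(G(m\triangleleft w_a)-G(m)\big)^2 .$$
Sum over $r$ and apply (1). ∎

*Proof of Lemma 4.2.* We use the Efron–Stein inequality [19]: the variance of a bounded function of independent variables is at most the sum of its expected variances in each variable, the others being held fixed. Here the variables are $O$ and the indicators $\xi'_a$ of $B'$.

For $O$, fix $m'=m\triangleleft B'$. By Lemma 4.1, the variance in $O$ is at most
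$$\sum_a\Pr[O=a]\,\big(G(m'\triangleleft w_a)-G(m')\big)^2\le\frac1{4M}.$$

For $\xi'_a$, let $m''=m\triangleleft B'\triangleleft w_O$, and let $D_a$ be the change in $G(m'')$ when $\xi'_a$ goes from $0$ to $1$. Since $D_a$ does not depend on $\xi'_a$, this variable contributes
$$q'_a(1-q'_a)\,\mathbb E D_a^2=q'_a\,\mathbb E\big[\mathbf 1_{\xi'_a=0}\,D_a^2\big].$$

Suppose that $\xi'_a=0$. Switching it on leaves $m''$ unchanged if a later write has the same register, and otherwise produces $m''\triangleleft w_a$. So the indicators together contribute at most
$$\frac1M\,\mathbb E\sum_a q_a\big(G(m''\triangleleft w_a)-G(m'')\big)^2\le\frac1{4M},$$
again by Lemma 4.1. ∎

## B Proof of the Concentration Theorem

We analyze the idealized experiment, and condition on a clean run at the end.

### B.1 Sizes and Call Probabilities

For $x\ge16$ we have $36\log x\le x^2$. Hence
$$N_j^3=2^{36N_{j+1}\log N_{j+1}}\le2^{N_{j+1}^3}.$$
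It follows that $N_0\le\mathrm{tow}_t(d^3)\le n$, so there are enough processes. Since $N_j\ge2N_{j+1}$, we also have $\sum_{i=1}^t1/N_i\le2/d$.

The expected number of calls to a given ticket of generation $j<t$ is at most
$$\frac1{N_j}\Big(N_{j+1}+\sum_{u=1}^{2N_{j+1}}M_{j+1}^{\,u-1}\Big)\le\frac{K_j}{N_j}=:\eta_j .$$
Here the first term counts promotions and the sum counts batches. As $N_j\eta_j^2=1/K_j\le1/N_{j+1}$,
$$\sum_{j<t}N_j\eta_j^2\le\frac2d .\tag{2}$$

The opportunities to call a given ticket are independent, so it is called at least twice with probability at most $\eta_j^2/2$. By (2),
$$\Pr[\text{clean}]\ge1-\frac1d .\tag{3}$$

### B.2 Decomposing the Variance

Associate a random variable $Z_\tau$ with each ticket $\tau$. For $\tau=(0,b)$, it consists of the input and tape of process $b$. Otherwise, it consists of the batch indicators and the promotion choice of slot $\tau$. These variables are independent, and we order them lexicographically.

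Let $J$ be a further independent, uniformly chosen ticket of generation $t$, and let $f$ be the value of $\varphi$ on its state. The average of $\varphi$ over generation $t$ is $A=\mathbb E[f\mid(Z_\tau)_\tau]$. Martingale increments are orthogonal, so
$$\operatorname{Var}A=\sum_\tau V_\tau,\qquad V_\tau=\mathbb E\operatorname{Var}\big(\mathbb E[f\mid Z_{\le\tau}]\ \big|\ Z_{<\tau}\big).\tag{4}$$

Put $\eta_t=1/d$.

**Lemma B.1.** *If $\tau$ has generation $0$, then $V_\tau\le\eta_0^2/2$. If it has generation $i\ge1$, then $V_\tau\le\eta_i^2/2+1/M_i$.*

*Proof.* Let $i$ be the generation of $\tau$, and fix $Z_{<\tau}$ throughout. Let $U$ be the event that $\tau$ is called at least once or equals $J$. This event is determined by $J$ and the slots after $\tau$, so it is independent of $Z_{\le\tau}$. Its probability is at most $\eta_i$. Write
$$\mathbb E[f\mid Z_{\le\tau}]=R+\Pr[U^c]\,H,\qquad R=\mathbb E[f\mathbf 1_U\mid Z_{\le\tau}],\qquad H=\mathbb E[f\mid Z_{\le\tau},U^c].$$
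Since $0\le R\le\eta_i$, its variance is at most $\eta_i^2/4$. The variance of the sum is therefore at most
$$\eta_i^2/2+2\operatorname{Var}H .$$

On $U^c$, the state stored in $\tau$ is never used. If $i=0$, or if $\tau$ is the last ticket, then $H$ does not depend on $Z_\tau$ and we are done.

Otherwise, let $\tau^+$ be the next slot. The event $U^c$ places a separate condition on each later elementary choice: the batch indicators for $\tau$ are zero, and the promotions and $J$ avoid $\tau$. These choices therefore remain independent given $U^c$. All other batch indicators keep their distributions.

List the writes $w_1,\dots,w_\ell$ of the tickets, other than $\tau$, that are eligible for the batch of $\tau^+$. Let $q_a$ be their probabilities in that batch. All these tickets precede $\tau$, so the list is fixed by $Z_{<\tau}$.

Let $F(m)$ be the expectation of $f$, given $U^c$, when the experiment resumes from memory $m$ just after the batch of $\tau^+$. Calls do not alter tickets, and the state of $\tau$ is not used. So $F$ depends neither on $Z_\tau$ nor on the indicators of that batch. With $G$ as in Section 4.1,
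$$H=G(m_0\triangleleft B'\triangleleft w_O),$$
where $m_0$ is the memory before slot $\tau$, $B'$ is its batch, and $O$ is its promotion choice.

It remains to check the hypotheses of Lemma 4.2 with $M=M_i$.

- For a ticket of generation $j<i$, the batch probability grows from slot $\tau$ to slot $\tau^+$ by the factor $M_{j+1}\ge M_i$.
- A ticket of generation $i-1$ is promoted in slot $\tau$ with probability $1/N_{i-1}$. Its batch probability in slot $\tau^+$ is at least $M_i/N_{i-1}$, because $u\ge2$ there.
- Any ticket of generation $i$ in the list has probability zero in both parts of slot $\tau$.

Hence $\operatorname{Var}H\le1/(2M_i)$, which proves the lemma. ∎

### B.3 Summing the Contributions

There are $N_i$ tickets of generation $i$, and $N_i/M_i=1/N_i$. By (2), (4) and Lemma B.1,
$$\operatorname{Var}A\le\frac12\sum_{j=0}^tN_j\eta_j^2+\sum_{i=1}^t\frac1{N_i}\le\frac12\Big(\frac2d+\frac1d\Big)+\frac2d=\frac7{2d}.$$
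Finally, by (3),
$$\operatorname{Var}(A\mid\text{clean})\le\mathbb E\big[(A-\mathbb EA)^2\mid\text{clean}\big]\le\frac{\operatorname{Var}A}{\Pr[\text{clean}]}\le\frac7{2(d-1)}\le\frac4d .$$
Cleanness is independent of the inputs and tapes. So the conditioned experiment is exactly the execution described in Theorem 4.3. ∎

## C Iterated Logarithms

*Proof of Lemma 4.4.* We have $d^3\le2^{16}x^9$, so $\log(d^3)\le16+9\log x$.

If $x\ge128$, this is at most $x$, and $\log^*(d^3)\le\log^* x+1$. If $1<x<128$, it is at most $79$, and $\log^*(d^3)\le5\le\log^* x+4$. In both cases
$$\log^*\mathrm{tow}_t(d^3)=t+\log^*(d^3)<\log^* n .$$
The claim follows because $\log^*$ is monotone. ∎

## D The Matching Protocols

*Proof of Theorem 3.3(2).* Put
$$r_0=\log^* n-\log^* k+1,\qquad c=\lceil\log(1/\varepsilon)\rceil+5,\qquad L=r_0+c .$$
The protocol runs in epochs of $L+2=T$ rounds, each taking one step. Every round uses a fresh array with one register per process. A process writes its own entry and sees that entry together with all earlier ones.

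On entering an epoch, a process forms a *candidate* from its current value, its identity and $L$ fresh random priorities. It then proceeds as follows.

1. In round $r\le L$, it writes its candidate and adopts the visible candidate with the greatest $r$-th priority.
2. In round $L+1$, it takes its candidate's value as its current value and writes it. It raises a flag if it sees at most $k$ distinct values.
3. In round $L+2$, it writes its value and flag. If every visible entry is flagged, it decides its value and halts. Otherwise it adopts a flagged value if it sees one, and enters the next epoch.

*Safety.* Values are only copied, so validity holds. In any epoch, the last process to raise a flag has seen all the flagged values, so there are at most $k$ of them.

Consider the first epoch in which some process decides. The first entry written in round $L+2$ is then flagged, and every process completing that round sees it. So all decisions in this epoch, and all values carried into later epochs, are among the flagged values.

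*Progress.* Fix the schedule and the coins of earlier epochs. This determines which processes take each round of the current epoch, and in what order. Suppose first that the priorities are uniform reals. Let $m_r$ be the number of distinct candidates held after round $r$, or $1$ if there are none.

The order in which candidates first appear in round $r$ is independent of their $r$-th priorities. Only the left-to-right maxima survive. Writing $H_m$ for the $m$-th harmonic number,
$$\mathbb E[m_r\mid m_{r-1}]\le H_{m_{r-1}} .$$

We have $H_m\le1+\ln m$, and $1+\ln x\le\max(16,\log x)$ for $x\ge1$. Jensen's inequality gives $\mathbb Em_r\le\max(16,\log\mathbb Em_{r-1})$. Starting from $m_0\le n$, it follows that $\mathbb Em_{r_0}\le\max(16,k)\le16k$.

Next, $H_m-1\le(m-1)/2$, so $\mathbb E[m_L-1]\le16k/2^c$. By Markov's inequality, $\Pr[m_L>k]\le\varepsilon/2$.

Now truncate the priorities to $\lceil\log(n^2L/\varepsilon)\rceil$ bits and break ties by identity. This changes the execution with probability at most $\varepsilon/2$.

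When $m_L\le k$, every process that completes the epoch decides. So, given that an epoch is reached, it is the last with probability at least $1-\varepsilon$. Both bounds follow. ∎

*Proof of the converse in Theorem 5.2.* Each thread draws a fair bit as its value and runs only the $L$ priority rounds, with $k=1$ and $\varepsilon=1-2p$. With probability at least $2p$, a single candidate remains. This event and the identity of that candidate are independent of the bits. Each unanimous outcome therefore has probability at least $p$. ∎
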